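# The arithmetic standard conjectures for toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract**

Gillet and Soulé conjectured that the hard Lefschetz theorem and the Hodge index inequalities hold in arithmetic Chow rings. This paper proves both statements, in every codimension, for all smooth projective split toric schemes over a number ring and all arithmetically ample line bundles with torus invariant metric. For general toric schemes the full statement was known only after rescaling the metric by an unspecified constant. We also prove a descent theorem for birational morphisms. It gives the conjectures, with invariant metrics, for a family of flag schemes that includes the complete flag schemes of $GL_4$ and $GL_5$.

## 0. *Introduction*

Let $\mathcal O$ be the ring of integers of a number field of degree $d$. Let $Y$ be a smooth projective $\mathcal O$-scheme with geometrically connected fibres of dimension $n$, and put $N=n+1$. We write $V^p=\widehat{CH}{}^p(Y)_{\mathbf R}$ for the arithmetic Chow groups with real coefficients and $\deg:V^N\to\mathbf R$ for the arithmetic degree. The references for these are [GS1] and [GS2].

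Forms of type $(p,p)$ on $Y(\mathbf C)$ are understood to be real, with complex conjugation acting on them by $(-1)^p$. There are ring homomorphisms $\zeta$ from $V$ onto $CH(Y)_{\mathbf R}$ and $\omega$ from $V$ to closed forms. The kernel of $\zeta$ consists of the classes $a(\eta)$ of forms taken modulo $\operatorname{Im}\partial+\operatorname{Im}\bar\partial$, and
$$\omega(a(\eta))=dd^c\eta,\qquad a(\eta)x=a(\eta\,\omega(x)),\qquad \deg a(\eta)=\tfrac12\int_{Y(\mathbf C)}\eta .$$
By Dirichlet's unit theorem, $a(f)=0$ for a locally constant function $f$ whose $d$ values add up to zero. Put $\varepsilon=a(1)$, so that $\varepsilon^2=0$. Rescaling a metric adds a multiple of $\varepsilon$ to its first Chern class.

Call $\ell\in V^1$ *Kähler* if $\omega(\ell)$ is a Kähler form. Consider the following two statements, each for all $p$ with $2p\le N$.

**(HL)** The map $\ell^{N-2p}:V^p\to V^{N-p}$ is bijective.

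**(HI)** If $0\ne x\in V^p$ and $\ell^{N+1-2p}x=0$, then $(-1)^p\deg(x^2\ell^{N-2p})>0$.

These are the arithmetic standard conjectures of [GS2]. In their sharp form they are expected whenever $\ell$ is the class of an arithmetically ample hermitian line bundle [Zhang, Conjecture 2.1.1]. We will use only two consequences of arithmetic ampleness: $\ell$ is Kähler, and every $\mathcal O$-point $v$ has positive height $\deg(\ell|_v)$.

Here is what was known.

- The index inequality in codimension one is proved in [Moriwaki].
- [Künnemann] reduces the conjectures to the Arakelov Chow groups and settles projective space.
- [KT] settles the Grassmannian of planes with its natural metric, using estimates for Racah polynomials.
- For toric schemes and flag schemes, [Takeda] proves (HL) and (HI) for $\ell+c\varepsilon$ when $c$ is sufficiently large. This does not decide the conjectures for a given $\ell$.

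This paper has two main results.

(1) Let $Y$ be toric and let $\omega(\ell)$ be a Kähler form invariant under the compact torus. Then (HL) and (HI) hold as soon as the torus fixed points have nonnegative height (Theorem 1.4). In particular they hold for every arithmetically ample invariant $\ell$. The proof attaches to $\ell$ an operator $D(\ell)$ on the ordinary Chow ring whose positivity is equivalent to the conjectures. It then shows that positivity passes from the components of the divisor of a small section to the ambient scheme. This occupies Section 1.

(2) Nonnegativity of $D$ descends along birational morphisms (Theorem 2.3). The difficulty here is analytic, since a Kähler form degenerates when it is pulled back. We handle it with a norm estimate for the infinite dimensional space $V$. As an application we prove the conjectures for the schemes of flags $F_1\subset F_2\subset F_{m-2}\subset F_{m-1}$ in rank $m\geq4$, for every arithmetically ample $U(m)$-invariant class (Theorem 2.4). This occupies Section 2.

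Arbitrary non-invariant metrics and arbitrary flag schemes are not covered.

## 1. *The Lefschetz operator and toric varieties*

We say that $Y$ is of *Tate type* if the cycle map $CH(Y)_{\mathbf R}\to H^*(Y_\sigma(\mathbf C),\mathbf R)$ is bijective for every complex embedding $\sigma$. This holds if $Y$ has a cellular decomposition over $\mathcal O$, and so for smooth projective split toric schemes.

From now on $Y$ is of Tate type and $\ell$ is Kähler. Put $H=CH(Y)_{\mathbf R}$ and $\lambda=\zeta(\ell)$, and write $\omega$ also for the form $\omega(\ell)$. On $H$ we use the perfect pairing $(x,y)=\frac12\int_{Y(\mathbf C)}xy$. The classical hard Lefschetz theorem and Hodge–Riemann relations hold for $(H,\lambda)$.

We first split off an infinite dimensional summand of $V$ (1.1) and describe its complement (1.2). These reductions are in substance those of [Künnemann] and [KT]. Proofs are included because Section 2 needs the exact formulas. The inductive step is in 1.3, toric schemes are treated in 1.4, and 1.5 gives further examples.

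**1.1. *The analytic summand.*** Define
$$V_{\rm Ar}=\{x:\omega(x)\text{ is harmonic}\},\qquad V_{\rm an}=\{a(\eta):\eta\text{ is orthogonal to the harmonic forms}\}.$$
By Hodge theory and the $dd^c$-lemma, $V=V_{\rm Ar}\oplus V_{\rm an}$. Moreover $z\mapsto\omega(z)$ identifies $V_{\rm an}^p$ with the space $E^p$ of exact $(p,p)$-forms. The two summands are stable under $\ell$ and orthogonal for the pairing $\deg(xy)$. Let $G$ be the Green operator of the Laplacian $dd^*+d^*d$.

*Proposition.* (HL) and (HI) hold on $V_{\rm an}$. More precisely, let $z\in V_{\rm an}^p$ and $r=N-2p\ge0$, and suppose that $\ell^{r+1}z=0$. Then
$$(-1)^p\deg(z^2\ell^r)=2\pi\,r!\,\|d^*G\,\omega(z)\|_{L^2}^2 .$$

*Proof.* Let $L$ be multiplication by $\omega$, let $L^*$ be its adjoint, and put $d'=4\pi d^c=i(\bar\partial-\partial)$. The Kähler identities read
$$[L,d^*]=d',\qquad [L,d'^*]=-d,\qquad [d,L^*]=d'^*.$$
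On $E$ define $\Lambda=L^*-d^*d'^*G$. For $u\in E$ both $dL^*u$ and $dd^*d'^*Gu$ equal $d'^*u$. So $\Lambda u$ is closed. It is also orthogonal to the harmonic forms, and hence lies in $E$.

The commutator $[L,d^*d'^*G]=(d'd'^*-d^*d)G$ is the identity on $E$. Therefore $[L,\Lambda]=2p-n-1=2p-N$ on $E^p$. Thus $E$ is a locally finite $\mathfrak{sl}_2$-module, which proves (HL). For later use, note that $\Lambda$ is adjoint to $L$ for the inner product $\langle Gu,v\rangle_{L^2}$ on $E$.

Now put $u=\omega(z)$ and $\beta=d^*Gu$, so that $d\beta=u$. Since $d'u=0$, we have $L^{r+1}\beta=d^*GL^{r+1}u=0$. As $\beta$ has degree $2p-1=n-r$, it is pointwise primitive. Further, $\beta=d'\eta$ for the $(p-1,p-1)$-form $\eta=d'^*G\beta$, and $z=a(4\pi\eta)$. Stokes' theorem gives
$$\deg(z^2\ell^r)=2\pi\int\eta\,d\beta\,\omega^r=-4\pi i\int\partial\eta\wedge\bar\partial\eta\wedge\omega^r .$$
The form $\partial\eta$ is primitive of type $(p,p-1)$, and $\|\beta\|^2=2\|\partial\eta\|^2$. The pointwise Hodge–Riemann relation now gives the stated formula, and with it (HI). ∎

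**1.2. *The operator $D(\ell)$.*** The map $\zeta:V_{\rm Ar}\to H$ is onto, and its kernel consists of the classes $a(\theta)$ with $\theta$ harmonic. At each archimedean place $\theta$ represents an element of $H$. By the unit theorem, $a(\theta)$ depends only on the average of these elements over all embeddings. So the kernel is $\varepsilon V_{\rm Ar}$. The formula $\deg(\varepsilon xy)=(\zeta x,\zeta y)$ shows that multiplication by $\varepsilon$ identifies $H$ with this kernel.

*Proposition.* There are a unique graded linear section $s:H\to V_{\rm Ar}$ of $\zeta$ and a unique operator $D=D(\ell)$ of degree zero on $H$, commuting with $\lambda$, such that
$$\ell s=s\lambda+\varepsilon sD .$$
One has $\deg(sx\cdot sy)=0$ for all $x,y$. The operator $D$ is self-adjoint and diagonalizable over $\mathbf R$. Replacing $\ell$ by $\ell+c\varepsilon$ leaves $s$ unchanged and replaces $D$ by $D+c$. In addition:

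(i) Every eigenvalue $q$ of $D$ has a primitive eigenvector $\alpha\in H^p$ for some $p$. With $r=N-2p\ge1$, one has $\ell^r s\alpha=rq\,\varepsilon s(\lambda^{r-1}\alpha)$.

(ii) (HL) and (HI) both hold if and only if $D>0$, that is, all eigenvalues of $D$ are positive.

(iii) If $D\ge0$, then (HI) holds with $\ge$ in place of $>$.

*Proof.* The operator $\lambda$ makes $H$, and hence $\operatorname{End}(H)$, a finite dimensional $\mathfrak{sl}_2$-module. Consequently $\operatorname{ad}\lambda$ is injective on operators of degree $-1$. Its image there is a complement, among operators of degree zero, to those commuting with $\lambda$.

Start with any graded section $s_0$ and write $\ell s_0=s_0\lambda+\varepsilon s_0D_0$. Every other section is $s_0+\varepsilon s_0C$ with $C$ of degree $-1$. This change replaces $D_0$ by $D_0+[\lambda,C]$. Existence and uniqueness follow, as does the statement about $\ell+c\varepsilon$.

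Write $\deg(sx\cdot sy)=(C'x,y)$ with $C'$ of degree $-1$. The equality $\deg(\ell sx\cdot sy)=\deg(sx\cdot\ell sy)$ says that $[C',\lambda]=D^\dagger-D$, where $D^\dagger$ is the adjoint of $D$. The right side commutes with $\lambda$. So both sides vanish and $C'=0$.

Thus $D$ acts on each primitive space as a self-adjoint operator for the definite form $(\alpha,\lambda^{n-2p}\alpha')$. Choose orthogonal bases of eigenvectors. Then $V_{\rm Ar}$ is the orthogonal sum, over these basis vectors $\alpha$, of the $\ell$-stable spaces
$$M_\alpha=\operatorname{span}\{s(\lambda^j\alpha),\ \varepsilon s(\lambda^j\alpha):0\le j\le n-2p\}.$$
If $D\alpha=q\alpha$, then $M_\alpha$ is the cohomology of $\mathbf P^{n-2p}\times\mathbf P^1$, shifted in degree by $p$, with $\ell$ acting as $\lambda+q\varepsilon$. Its pairing is the intersection pairing times a constant of sign $(-1)^p$. This gives (i).

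For $q>0$ the class $\lambda+q\varepsilon$ is Kähler, so (HL) and (HI) hold on $M_\alpha$. For $q\le0$ the element $s\alpha$ violates (HI). Together with Proposition 1.1 this gives (ii).

Finally let $q=0$. An element of $M_\alpha$ of degree $p'\le N/2$ killed by $\ell^{N+1-2p'}$ has no $\varepsilon$-component. The form in (HI) therefore vanishes on it. This gives (iii). ∎

When $n=0$, the operator $D$ is the number $2\deg(\ell)/d$.

**1.3. *From divisors to the ambient scheme.*** Suppose that $\ell$ is represented by a real divisor $\sum a_iZ_i$ with Green function $g$, where each $Z_i$ is smooth over $\mathcal O$. For $y\in V^n$ there is the standard formula [BGS, 2.3]
$$\deg(y\ell)=\sum_i a_i\deg(y|_{Z_i})+\tfrac12\int_{Y(\mathbf C)}g\,\omega(y).\tag{1.3.1}$$
For a section $f$ of a hermitian line bundle one has $g=-\log\|f\|^2$. So the condition $g\ge0$ says that $\|f\|\le1$.

*Proposition.* Let $n\ge1$. Suppose that $a_i\ge0$, that $g\ge0$, and that each $Z_i$ is of Tate type with $D(\ell|_{Z_i})\ge0$. Then $D(\ell)>0$.

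*Proof.* Suppose that $-c$ is an eigenvalue of $D(\ell)$ with $c\ge0$, and put $\ell_c=\ell+c\varepsilon$. By Proposition 1.2(i) there is $x\in V^p$, with $r=N-2p\ge1$, such that
$$\ell_c^{\,r}x=0$$
and $\omega(x)$ is a nonzero primitive harmonic form. The class $\ell_c$ is represented by $(\sum a_iZ_i,\ g+c)$. So (1.3.1) gives
$$0=\sum_i a_i(-1)^p\deg\big((x^2\ell_c^{\,r-1})|_{Z_i}\big)+\tfrac12\int(g+c)(-1)^p\omega(x)^2\omega^{r-1}.$$

The scheme $Z_i$ has dimension $N-1$. We have $2p\le N-1$ and $r=(N-1)+1-2p$. Thus the equation $\ell_c^{\,r}x=0$ restricts to exactly the hypothesis of (HI) on $Z_i$. By Proposition 1.2(iii), every term of the sum is nonnegative.

Since $r-1=n-2p$ and $\omega(x)$ is pointwise primitive, $(-1)^p\omega(x)^2\omega^{r-1}$ is a positive multiple of $|\omega(x)|^2\omega^n$. The function $g+c$ is nonnegative. It cannot vanish on a nonempty open set, because $dd^cg=\omega$ away from the divisor. So the integral is strictly positive, a contradiction. ∎

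The strategy of deducing hard Lefschetz from the Hodge–Riemann relations on divisors, and then fixing signs by a deformation, is taken from [McMullen] and [dCM]. Here the deformation is the rescaling of the metric.

**1.4. *Toric schemes.***

*Theorem.* Let $X$ be a smooth projective split toric scheme over $\mathcal O$ of relative dimension $n\ge1$. Let $\ell$ be a Kähler class whose form is invariant under the compact torus. If every torus fixed point has nonnegative height, then (HL) and (HI) hold for $\ell$ in every codimension.

*Proof.* The closures of torus orbits are smooth projective toric schemes, and the hypotheses pass to them. Those of relative dimension zero have $D\ge0$ by assumption. By induction on $n$ and Propositions 1.3 and 1.2(ii), it is enough to represent $\ell$ by an effective combination of toric divisors with a nonnegative Green function.

Fix a torus fixed point $v$, and let $U\simeq\mathbf A^n$ be the toric chart with origin $v$. The components $Z_i$ of $X\setminus U$ span $CH^1(X)_{\mathbf R}$. So $\ell$ has a representative $(\sum a_iZ_i,g)$. The divisor $\sum a_iZ_i$ is ample and its support function vanishes on the cone of $v$. The convexity criterion for ampleness gives $a_i>0$ [Fulton, 3.4].

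Fix an embedding $\sigma$ and let $\tau$ belong to the compact torus. The function $\tau^*g-g$ on $X_\sigma(\mathbf C)$ is smooth and pluriharmonic, hence constant. It vanishes at $v$. So $g$ is invariant.

On $U_\sigma(\mathbf C)=\mathbf C^n$ the function $g$ is smooth and plurisubharmonic. Therefore
$$g(z)=\frac1{2\pi}\int_0^{2\pi}g(e^{i\theta}z)\,d\theta\ \ge\ g(v_\sigma).$$
We also have $\sum_\sigma g(v_\sigma)=2\deg(\ell|_v)\ge0$. Adding to $g$ a locally constant function of sum zero does not change $\ell$. So we may arrange that all the numbers $g(v_\sigma)$ are equal. They are then nonnegative, and $g\ge0$. ∎

*Corollary.* Drop the assumption on heights, and let $e$ be the least height of a fixed point. Let $x\in V^p$ have nonzero primitive harmonic form $\omega(x)$, and put $r=n+1-2p$. Then
$$(-1)^p\deg(x^2\ell^r)\ >\ \frac{re}{d}\,(-1)^p\int_{X(\mathbf C)}\omega(x)^2\omega^{r-1}.$$

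*Proof.* The theorem applies to $\ell-(2e/d)\varepsilon$, so $D(\ell)>2e/d$. With $\alpha=\zeta x$, Proposition 1.2 gives $\deg(x^2\ell^r)=r(D\alpha,\lambda^{r-1}\alpha)$. ∎

Invariance was used only to obtain $g\geq0$ on each orbit closure. So the theorem also holds for any metric of positive curvature, invariant or not, for which the monomial sections at the vertices of the polytope have norm at most $1$.

**1.5. *Examples.*** Proposition 1.3 makes no reference to a torus. In both examples below, projective spaces carry Fubini–Study metrics, so homogeneous coordinates have norm at most $1$.

*Example 1.* (Point-hyperplane flags.) For $m\ge3$ let $X\subset\mathbf P^{m-1}\times\mathbf P^{m-1}$ be given by $\sum x_ky_k=0$. Let $\ell$ be a positive combination of the two hyperplane classes.

For $i,j\geq1$ with $(i,j)\ne(1,1)$, define $X_{i,j}\subset X$ by $x_k=0$ for $k>i$ and $y_k=0$ for $k>j$. If $i\le j$ this is a $\mathbf P^{j-2}$-bundle over $\mathbf P^{i-1}$, and the other case is symmetric. So it is of Tate type. On $X_{i,j}$ the sections $x_i$ and $y_j$ cut out $X_{i-1,j}$ and $X_{i,j-1}$, where an undefined symbol means the empty set. Induction gives (HL) and (HI) for $\ell$.

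*Example 2.* (Stable rational curves.) For $m\ge4$ the cross ratios embed $\overline M_{0,m}$ in a product of projective lines [GHP]. Let $\ell$ be a positive combination of the pulled back hyperplane classes.

The closed boundary strata are products of smaller such moduli spaces. They are of Tate type by the blow-up construction of [Keel]. On a stratum, each cross ratio has a homogeneous coordinate that does not vanish identically. Its divisor is supported on smaller strata. Induction again gives (HL) and (HI).

## 2. *Birational descent and flag varieties*

Divisors of small sections are usually singular, so we want to be able to pass to a birational model before applying Proposition 1.3. We introduce Hodge norms in 2.1 and bound their growth in 2.2. Descent is proved in 2.3 and applied in 2.4.

**2.1. *Hodge norms.*** Let $M$ be a graded space with a symmetric pairing $B$ of total degree $N$. Let $\ell$ be a self-adjoint operator of degree one satisfying (HL) and (HI). Then $\ell$ belongs to a unique $\mathfrak{sl}_2$-triple $(\ell,h,\Lambda)$ with $h=2p-N$ on $M^p$. For primitive $u\in M^p$ and $r=N-2p$ set
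$$*(\ell^ju)=(-1)^p\frac{j!}{(r-j)!}\,\ell^{r-j}u,\qquad \langle x,y\rangle=B(x,*y).$$
This defines an inner product. The operator $*$ is an isometric involution, and $\Lambda=*\ell*$ is the adjoint of $\ell$. The operator norm of $\ell$ is bounded in terms of $N$ alone.

On $M^p$ one has $*=(-1)^pw$, where $w=e^{\ell}e^{-\Lambda}e^{\ell}$. Hence the construction is compatible with tensor products.

All this applies to $(H,\lambda)$, with $n$ in place of $N$. It applies to $(V,\ell)$ when $D(\ell)>0$. For $x,y\in H$ and $z\in V_{\rm an}$ we then have
$$\|sx+\varepsilon sy+z\|^2=\langle Dx,x\rangle+\langle D^{-1}y,y\rangle+2\pi\|d^*G\omega(z)\|^2_{L^2}.\tag{2.1.1}$$
Indeed, on each $M_\alpha$ this is the tensor product rule, since $\|1\|^2=q$ and $\|\varepsilon\|^2=q^{-1}$ in $(\mathbf R[\varepsilon]/\varepsilon^2,\,q\varepsilon)$. On $V_{\rm an}$ the two inner products agree on primitive elements by Proposition 1.1, and both make $\Lambda$ adjoint to $\ell$.

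**2.2. *A norm estimate.*** The next statement is an infinite dimensional analogue of Schmid's norm estimate [Schmid]. The idea of comparing with a standard $\mathfrak{sl}_2$-module and using convexity comes from [SS].

*Proposition.* Let $\kappa,A\in V^1$, with $\omega(\kappa)$ semipositive and $A$ Kähler. Put $\ell_t=t\kappa+A$. Suppose that there is $c>0$ with $D(\ell_t)\ge c$ for all $t\ge1$, and let $\|\cdot\|_t$ be the Hodge norm of $\ell_t$. If $y$ is homogeneous and $\kappa^{m+1}y=0$, then $\|y\|_t^2=O(t^m)$ as $t\to\infty$.

*Proof.* Fix homogeneous elements $e_i\in V$ lifting a basis of $H$.

*Step 1.* (Polynomial growth.) Call a quantity *moderate* if it is bounded by a constant times a power of $t$. We claim that $\|z\|_t$ is moderate for every fixed $z\in V$.

The forms $\omega_t=\omega(\ell_t)$ satisfy $\omega_1\le\omega_t\le t\omega_1$. So the $L^2$ norms for $\omega_t$ and $\omega_1$ agree up to moderate factors. The same holds for the Hodge norms on $H$, because harmonic forms minimize the $L^2$ norm in their class.

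The exact part of $\omega(z)$ for the metric $\omega_t$ thus has moderate $L^2$ norm. By Hodge theory for the fixed metric $\omega_1$, it equals $d\beta$ for a form $\beta$ of moderate norm. The operator $d^*G$ produces the solution $\beta$ of least norm. Hence the component $z_{\rm an}$ has moderate Hodge norm. It follows that
$$\deg(z_{\rm Ar}z'_{\rm Ar})=\deg(zz')-\deg(z_{\rm an}z'_{\rm an})$$
is moderate for fixed $z,z'$.

Let $s_0$ be the section sending $\zeta e_i$ to $(e_i)_{\rm Ar}$, and write $z_{\rm Ar}=s_0\zeta z+\varepsilon s_0u$. Then
$$(u,\zeta e_i)=\deg\big((z_{\rm Ar}-s_0\zeta z)\,(e_i)_{\rm Ar}\big),$$
so $u$ is moderate. Applying this to the elements $\kappa e_i$ and $Ae_i$ shows that the operator $D_0$ in the proof of Proposition 1.2 is moderate.

The operators $C$ and $D$ in that proof are obtained from $D_0$ by taking orthogonal projections and inverting $\operatorname{ad}\lambda$ on its image in $\operatorname{End}(H)$. In Hodge norms these operations are bounded in terms of $n$. So $C$ and $D$ are moderate. The operator $D^{-1}$ is bounded by hypothesis. The claim now follows from (2.1.1).

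*Step 2.* (Variation of the norm.) Call a family in $V$ smooth if it has the form $\sum f_i(t)e_i+a(\eta_t)$ with $f_i$ and $\eta_t$ smooth. The dimension of the space of harmonic forms is constant. So the harmonic projection and the Green operator depend smoothly on $t$ [KS]. By the descriptions in 1.1 and 1.2, the operators $\Lambda$ and $*$ then carry smooth families to smooth families. We may therefore differentiate them. Derivatives are denoted by dots.

Multiplication by $\kappa$ has degree one and commutes with $\ell=\ell_t$. So there is an $\mathfrak{sl}_2$-equivariant map from the adjoint representation to $\operatorname{End}(V)$ sending $\ell$ to $\kappa$. It sends $h$ to $T=[\kappa,\Lambda]$. It sends $\Lambda=-w\ell w^{-1}$ to
$$-w\kappa w^{-1}=*\kappa*=\kappa^*,$$
the adjoint of $\kappa$. Equivariance gives
$$T=[\ell,\kappa^*]=T^*,\qquad [T,\ell]=2\kappa,\qquad *T*=-T.$$

Differentiating $[\ell,\Lambda]=h$ gives $[\ell,\dot\Lambda+\kappa^*]=0$. Since $\operatorname{ad}\ell$ is injective on operators of degree $-1$, we get $\dot\Lambda=-\kappa^*$.

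Put $S=*\,\dot*$. Differentiating $*^2=1$ and $*\ell*=\Lambda$ gives $*S*=-S$ and $[S,\ell]=-2\kappa$. So $S+T$ has degree zero and commutes with $\ell$. It therefore commutes with all of $\mathfrak{sl}_2$, and hence with $*$. It also anticommutes with $*$, so it is zero. We have shown that
$$\frac d{dt}\langle x,x'\rangle_t=-\langle Tx,x'\rangle_t,\qquad \dot T=-[\kappa,\kappa^*].\tag{2.2.1}$$

*Step 3.* (Convexity.) The identities (2.2.1) also hold for $\mathbf R[\xi]/\xi^{m+1}$, with Lefschetz operator $t\xi$ and with $\xi$ in place of $\kappa$. They pass to $V\otimes\mathbf R[\xi]/\xi^{m+1}$ with the product inner product. There $\kappa$ is replaced by $k=\kappa\otimes1+1\otimes\xi$, and $T$ by the corresponding sum.

Consider the element
$$\varphi=\sum_{j=0}^m(-1)^j\kappa^jy\otimes\xi^{m-j}.$$
Since $\kappa^{m+1}y=0$, we have $k\varphi=0$. For $F(t)=\|\varphi\|_t^2$, the identities (2.2.1) give
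$$F'=-\langle T\varphi,\varphi\rangle,\qquad F''=\|T\varphi\|^2+\|k^*\varphi\|^2 .$$
By Cauchy–Schwarz, $FF''\ge F'^2$. So $\log F$ is convex when $y\ne0$.

By Step 1, $\log F$ is bounded above by a constant plus a multiple of $\log t$. A convex function on $[1,\infty)$ with this property is nonincreasing. Hence
$$m!\,t^{-m}\|y\|_t^2=\|y\otimes\xi^m\|_t^2\le F(t)\le F(1).\qquad ∎$$

**2.3. *Descent.***

*Theorem.* Let $\pi:Y\to X$ be a birational morphism of schemes of Tate type. Let $\ell$ be a Kähler class on $X$ and $A$ a Kähler class on $Y$. Suppose that $D(t\pi^*\ell+A)\ge0$ for all $t\ge1$. Then $D(\ell)\ge0$. Consequently (HL) and (HI) hold on $X$ for $\ell+c\varepsilon$, for every $c>0$.

*Proof.* Suppose that $D(\ell)$ has an eigenvalue $-c<0$. Choose a primitive eigenvector $\alpha$ of degree $p$ and put $r=N-2p$. Set
$$\kappa=\pi^*(\ell+c\varepsilon),\qquad y=\pi^*(s\alpha),\qquad \ell_t=t\kappa+A .$$
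Then $\kappa^ry=0$ by Proposition 1.2(i), and $D(\ell_t)\ge tc$ by hypothesis. Proposition 2.2 gives $\|y\|_t^2=O(t^{r-1})$.

On the other hand, (2.1.1) gives, for some constant $c'>0$,
$$\|y\|_t^2\ \ge\ tc\,\|\pi^*\alpha\|_t^2\ \ge\ c't\,\big|\big(\pi^*\alpha,\ \zeta(\ell_t)^{r-1}\pi^*\alpha\big)\big| .$$
The last pairing is a polynomial in $t$. Its coefficient of $t^{r-1}$ is $(\alpha,\lambda^{r-1}\alpha)$, computed on $X$, and this is nonzero because $\alpha$ is primitive. So $\|y\|_t^2$ grows at least like $t^r$, a contradiction. ∎

**2.4. *Flag schemes.***

*Theorem.* Let $m\ge4$, and let $X$ be the scheme of flags $F_1\subset F_2\subset F_{m-2}\subset F_{m-1}$ in $\mathcal O^m$, with subscripts denoting ranks. Then (HL) and (HI) hold for every arithmetically ample class with $U(m)$-invariant curvature. For $m=4$ and $m=5$, the scheme $X$ is the complete flag scheme.

*Proof.* We place $X$ in a family of schemes to which 1.3 and 2.3 can be applied in turn. The constructions are made over $\mathbf Z$ and then extended to $\mathcal O$.

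*Step 1.* (The family.) Let $E_a\subset\mathbf Z^m$ be spanned by the first $a$ standard basis vectors. Let $x_1,\dots,x_m$ be the dual basis.

For $2\le b\le m$ and $k\ge0$, let $Y_{b,k}$ parametrize a plane $F\subset E_b$ together with lines $M_1,\dots,M_k\subset F$. For $1\le a<b$, let $Y_{a,b,k}$ parametrize the same data together with one more line $M_0\subset F\cap E_a$. These schemes are smooth and projective; for the second, choose $M_0$ first. The upper triangular group $B$ acts on them.

Let $Y$ be any one of these schemes. Let $Y'$ be any one of their analogues for the dual module with its ordered basis $x_1,\dots,x_m$, and call its plane $F'$. The lower unitriangular group $U^-$ acts on $Y'$. Define
$$W(Y,Y')=\{(y,y')\in Y\times Y':F'\text{ annihilates }F\}.$$
Then $X=W(Y_{m,1},Y'_{m,1})$.

*Step 2.* (Smoothness.) Consider the scheme of triples $(g,y,y')\in GL_m\times Y\times Y'$ for which $F'$ annihilates $gF$. For fixed $(y,y')$ this imposes four independent linear conditions on $g$. So the scheme is smooth over $\mathbf Z$, of codimension four.

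Over the big cell $U^-B$, the actions on $Y$ and $Y'$ identify this scheme with $U^-\times B\times W(Y,Y')$. Hence $W(Y,Y')$ is either empty or smooth of pure codimension four in $Y\times Y'$.

The diagonal torus acts on $W(Y,Y')$. The fixed scheme of a regular cocharacter is smooth, and it is closed in the fixed scheme of a product of Grassmannians. It is therefore a disjoint union of copies of $\operatorname{Spec}\mathbf Z$. The Białynicki-Birula decomposition over $\mathbf Z$ [Hesselink] then gives a cellular decomposition. Thus each connected component of $W(Y,Y')$ is of Tate type.

*Step 3.* (The induction.) Give the planes and lines the metrics induced from the standard one. A *standard class* on $W(Y,Y')$ is a combination, with all coefficients positive, of the arithmetic Chern classes of the duals of $\det F$, $\det F'$ and all the lines. Standard classes are Kähler.

We claim that a standard class has $D\ge0$ on every component of $W(Y,Y')$. We use induction on the dimension and, in a fixed dimension, on the number of factors of the form $Y_{b,k}$.

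Suppose first that neither factor has that form. On $Y=Y_{a,b,k}$ consider the divisors
$$Z_1=\{M_0\subset E_{a-1}\},\qquad Z_2=\{F\subset E_{b-1}\},\qquad Z_{3,j}=\{M_j=M_0\}.$$
Each is empty or belongs to our list:

- $Z_1=Y_{a-1,b,k}$.
- $Z_2=Y_{a,b-1,k}$ if $a<b-1$, and $Z_2=Y_{b-1,k+1}$ if $a=b-1$.
- $Z_{3,j}\simeq Y_{a,b,k-1}$.

Since $x_b$ vanishes on $M_0$, we have
$$\operatorname{div}(x_a|_{M_0})=Z_1,\qquad \operatorname{div}(x_a\wedge x_b|_{\det F})=Z_1+Z_2,\qquad \operatorname{div}(x_b|_{M_j})=Z_2+Z_{3,j}.$$
All these sections have norm at most $1$, and there are analogous sections on $Y'$.

By Step 2, each of these divisors meets $W(Y,Y')$ in the empty set or in a member of the family of codimension one. Standard classes restrict to standard classes. In positive relative dimension the claim now follows from Proposition 1.3 and induction. In relative dimension zero the sections vanish nowhere, so the height is nonnegative, as required.

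Suppose next that $Y=Y_{b,k}$; the other factor is treated in the same way. Forgetting $M_0$ gives a morphism $Y_{b-1,b,k}\to Y_{b,k}$. It is an isomorphism away from the locus $F\subset E_{b-1}$. On both sides this locus is empty or a smaller member of our list. By Step 2, the induced morphism
$$\pi:W(Y_{b-1,b,k},Y')\to W(Y_{b,k},Y')$$
is therefore birational, component by component. If $\ell$ is standard on the target and $A$ is standard on the source, then $t\pi^*\ell+A$ is standard. The claim follows from induction and Theorem 2.3.

*Step 4.* (Conclusion.) A Kähler class on $X$ with $U(m)$-invariant curvature has the form $\ell+c\varepsilon$ with $\ell$ standard. Coordinate flags have height zero for $\ell$, so arithmetic ampleness forces $c>0$. Then $D(\ell+c\varepsilon)>0$, and Proposition 1.2(ii) finishes the proof. ∎

*Remark.* For a general flag scheme one would like to use a Bott–Samelson resolution in Theorem 2.3. Its boundary strata correspond to subwords that need not be reduced. On such strata an ample class need not be an effective combination of boundary divisors, so Proposition 1.3 does not apply as it stands.
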